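# A short proof of a linear bound for the lengths of geodesics between two points

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $x,y$ be points of a closed Riemannian $n$-manifold of diameter $d$. We show that every interval $(L,L+2(n+1)d]$ with $L\ge0$ contains the length of a geodesic from $x$ to $y$. For $n=2$ this implies the theorem of Nabutovsky and Rotman on $k$ short geodesics on a 2-sphere, with a better bound. In every dimension it gives a curvature-free bound that is linear in $k$. We also give a short proof of their bound $2qd$ for the second shortest geodesic.

## 1. Introduction

Throughout, $M$ is a closed connected smooth Riemannian manifold of dimension $n\ge1$ and diameter $d$. The points $x,y\in M$ may coincide. Geodesics are counted as curves parametrized by arc length, and the constant geodesic counts when $x=y$.

### Known results

Serre [12] proved that infinitely many geodesics join $x$ to $y$. Schwarz [11] bounded the length of the $k$-th one by $Ck$, with $C$ depending on the metric. Nabutovsky and Rotman announced the following two bounds in [1] and proved them in [2] and [3].

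**(A)** ([1, Theorem 3]) If $M$ is diffeomorphic to $S^2$, then for every $k\ge1$ there are $k$ geodesics from $x$ to $y$ of length at most $(4k^2-2k-1)d$. If $x=y$, the bound is $(4k^2-6k+2)d$.

**(B)** ([1, Theorem 4]) If $q$ is the least index with $\pi_q(M)\ne0$, then there are two geodesics from $x$ to $y$ of length at most $2qd$. The case $x=y$ is due to Rotman [7].

They later improved (A) to $22kd$, and to $20kd$ when $x=y$ [4, 5]. The best previous bounds I know for surfaces are Cheng's $8kd$, and $6kd$ when $x=y$ [8]. In arbitrary dimension the best previous bound I know is $4nk^2d$, due to Nabutovsky and Rotman [6]. Linear bounds for $n>2$ have required further geometric hypotheses, and whether these can be removed is stated as open in [9]. The bound $kd$ conjectured in [1] is false [10].

### What is new

**Theorem 1.** *For every $L\ge0$ there is a geodesic from $x$ to $y$ with length in $(L,\,L+2(n+1)d\,]$.*

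Start with a minimizing geodesic and apply the theorem $k-1$ times. This gives:

**Corollary.** *For every $k\ge1$ there are $k$ geodesics from $x$ to $y$ whose lengths are pairwise different and at most*
$$\operatorname{dist}(x,y)+2(n+1)(k-1)d .$$

For $n=2$ this bound is at most $(6k-5)d$, and it equals $(6k-6)d$ when $x=y$. Both parts of (A) follow for every integer $k\ge 1$, because
$$(4k^2-2k-1)-(6k-5)=4(k-1)^2\ge0,$$
$$(4k^2-6k+2)-(6k-6)=4(k-1)(k-2)\ge0 .$$
The corollary also improves the bounds $8kd$ and $4nk^2d$. To my knowledge, Theorem 1 is new, as is the linear bound for $n>2$.

Section 2 recalls two classical facts, and Section 3 proves Theorem 1. Section 4 proves (B), so that both theorems of [1] are covered.

### The method

The earlier approach to $k$ geodesics first builds a nontrivial family of short loops. It then takes Pontryagin powers and uses min-max theory to extract distinct geodesics. Building the family is the hard part. In [1, 2] it requires the cut locus, a tree of geodesic digons, and a passage from analytic to smooth metrics. In [6] it requires rational homotopy theory and a shortening construction that is inductive in the dimension of the family.

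The proof of Theorem 1 uses none of this. Suppose the set of lengths has a long gap. We write down $n+1$ continuous operations on paths. Each adds at most about $2d$ to the length, and near any given endpoint one of them resets the length to a fixed level. We feed in an arbitrary path in tiny pieces and apply the operations in cyclic order. A reset occurs at least once in every $n+1$ steps, so the length stays bounded. Thus every family of paths can be deformed below one fixed length, contradicting Serre's theorem on loop space homology.

Two ingredients come from Nabutovsky and Rotman. One is to shorten a path after attaching a detour to $y$ and back [1]. The other is to use a gap in the lengths to shorten a long path progressively from its start [6]. The length bound obtained that way in [6] grows with the dimension of the family. The new step is to cut off the operations on a cover of $M$ itself and cycle through them, which makes the bound independent of the family.

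## 2. Notation and two classical facts

A *path* is a 1-Lipschitz map $\alpha:[0,T]\to M$ with $T\ge0$. Its *duration* $|\alpha|=T$ is at least its length, with equality for geodesics. Extend paths as constants beyond time $T$, and use the metric
$$\big||\alpha|-|\beta|\big|+\sup_{t\ge0}\operatorname{dist}(\alpha(t),\beta(t)).$$
Concatenation $\alpha\beta$, reversal $\bar\alpha$ and restriction to subintervals are continuous, and $|\alpha\beta|=|\alpha|+|\beta|$.

Let $P$ be the space of paths from $x$ to $y$, and put $P^b=\{\alpha\in P:|\alpha|\le b\}$. By the Arzelà–Ascoli theorem, $P^b$ is compact. The set of lengths of geodesics from $x$ to $y$ is
$$\Lambda=\{\|v\|:\ v\in T_xM,\ \exp_xv=y\},$$
which is closed. Let $r$ be the injectivity radius of $M$. Points at distance less than $r$ are joined by a unique minimizing geodesic, which depends continuously on them.

The first fact is Birkhoff's curve shortening.

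**Lemma 1.** *If $0<a\le b$ and $\Lambda\cap[a,b]=\emptyset$, there is a homotopy $R_s:P^b\to P^b$, $0\le s\le1$, with*
$$R_0\alpha=\alpha,\qquad |R_s\alpha|\le|\alpha|,\qquad |R_1\alpha|\le a .$$

*Proof.* Fix an integer $N>b/r$. Cut $\alpha$ into $N$ pieces of equal duration. Replace the initial fraction $s$ of each piece by the minimizing geodesic with the same ends, and let $s$ run from $0$ to $1$. Then do the same to the result with $N+1$ pieces. This is a homotopy from the identity to a map $B:P^b\to P^b$, and it does not increase duration.

The two subdivisions have no common interior cut point, so $|B\alpha|=|\alpha|$ only if $\alpha$ is a geodesic. Hence $|\alpha|-|B\alpha|$ has a positive lower bound on the compact set $\{\alpha\in P: a\le|\alpha|\le b\}$. Repeating the homotopy finitely many times gives $R$. ∎

The second fact rests on a theorem of Serre [12, Chapter IV]: *the loop space of a simply connected closed manifold of positive dimension has nonzero homology in infinitely many degrees, over any field.* For (A) only the case of $S^2$ is needed, where the homology is nonzero in every degree.

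**Lemma 2.** *For every $b$ there is $c>0$ such that the inclusion $P^c\to P$ is not homotopic to a map with values in $P^b$.*

*Proof.* Let $\Omega$ be the space of continuous curves $[0,1]\to M$ from $x$ to $y$. Rescaling time gives a continuous map $P\to\Omega$. Take homology over $\mathbb Z/2$. Then $H_*(\Omega)$ is infinite-dimensional. Indeed, if $\pi_1(M)$ is infinite, $\Omega$ has infinitely many components. Otherwise each component is homotopy equivalent to the loop space of the universal cover, and Serre's theorem applies.

Let $K\subset\Omega$ be compact. For large $N$, the inclusion of $K$ is homotopic to the uniformly close map that replaces $\omega$ by the broken geodesic with vertices $\omega(i/N)$; compare [13, §§16–17]. This has two consequences.

* The map $H_*(K)\to H_*(\Omega)$ has finite rank. This is because the broken geodesics with $N$ edges shorter than $r$ form an open subset of $M^{N-1}$, and a compact subset of a smooth manifold lies in a finite polyhedron.
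* Every class in $H_*(\Omega)$ comes from some $P^c$. This is because the class is carried by some $K$, and the broken geodesics become 1-Lipschitz when traversed in time $c=Nr$.

If the lemma failed for some $b$, the second consequence would make $H_*(P^b)\to H_*(\Omega)$ surjective. By the first, this map has finite rank, a contradiction. ∎

## 3. Proof of Theorem 1

Suppose that $\Lambda$ misses $(L,L+2(n+1)d]$. Since $\Lambda$ is closed, for small $\varepsilon\in(0,r)$ it also misses $[a,b]$, where
$$D=d+\varepsilon,\qquad a=L+\varepsilon,\qquad b=a+(n+1)(2D+\varepsilon).$$
Let $R_s$ be given by Lemma 1. We will deform every $P^c$ into $P^b$, contradicting Lemma 2.

### Step 1. A cover by $n+1$ sets

Take a fine triangulation of $M$. For $i=0,\dots,n$, let $U_i$ be the union of the open stars, in the barycentric subdivision, of the barycentres of the $i$-simplices. The sets $U_i$ cover $M$. The stars making up a given $U_i$ are disjoint, and we may assume that they have diameter less than $\varepsilon$.

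For $z\in U_i$, let $\tau_i(z)$ be the minimizing geodesic from $z$ to the centre of its star, followed by a fixed minimizing geodesic from that centre to $y$. Then $\tau_i$ is continuous on $U_i$, and $|\tau_i(z)|\le D$.

Choose an open cover $V_0,\dots,V_n$ of $M$ with $\overline{V_i}\subset U_i$. Choose continuous functions $\varphi_i:M\to[0,1]$ with support in $U_i$ and equal to $1$ on $V_i$.

### Step 2. The operations $S_0,\dots,S_n$

Let $\alpha$ be a path from $x$ to an arbitrary point $z$, with $|\alpha|\le b-D$. If $z\in U_i$, write $\tau=\tau_i(z)$, and let $\tau^s$ be the restriction of $\tau$ to $[0,s|\tau|]$. Since $\alpha\tau\in P^b$, we can define
$$
H_s\alpha=\begin{cases}\alpha\,\tau^s\,\overline{\tau^s},&0\le s\le1,\\[2pt] R_{s-1}(\alpha\tau)\,\bar\tau,&1\le s\le2.\end{cases}
$$
Thus we grow a detour to $y$ and back, and then shorten the part from $x$ to $y$. Put
$$S_i\alpha=H_{2\varphi_i(z)}\alpha\quad\text{if }z\in U_i,\qquad S_i\alpha=\alpha\quad\text{otherwise}.$$
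The map $S_i$ is continuous, because $H_0\alpha=\alpha$ and $\varphi_i$ has support in $U_i$. It has three properties.

1. $S_i\alpha$ is homotopic to $\alpha$ with fixed ends, continuously in $\alpha$. (Replace $\varphi_i$ by $t\varphi_i$, $0\le t\le1$.)
2. $|S_i\alpha|\le|\alpha|+2D$.
3. If $z\in V_i$, then $|S_i\alpha|\le a+D$.

From now on, read the indices of $S_i$ and $V_i$ modulo $n+1$.

### Step 3. Applying the operations cyclically

Fix $c>0$. Choose $N$ so large that $c/N\le\varepsilon$ and every subset of $M$ of diameter at most $nc/N$ lies in some $V_i$. Cut each $\gamma\in P^c$ into $N$ pieces of equal duration, $\gamma=\gamma_1\cdots\gamma_N$, and let $z_j$ be the endpoint of $\gamma_j$. Let $\beta_0$ be the path of duration $0$ at $x$, and define paths $\beta_j$ from $x$ to $z_j$ by
$$\beta_j=S_j(\beta_{j-1}\gamma_j),\qquad j=1,\dots,N.$$
We must check that $S_j$ is only applied to paths of duration at most $b-D$.

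Call $j$ a *reset* if $j=0$ or $z_j\in V_j$. Any $n+1$ consecutive points $z_j$ lie in a single $V_i$, and one of their indices is congruent to $i$ modulo $n+1$. That index is a reset. So if $m_j$ denotes $j$ minus the last reset not exceeding $j$, then $m_j\le n$.

We claim that $\beta_j$ is defined and satisfies
$$|\beta_j|\le a+D+m_j(2D+\varepsilon).\tag{$*$}$$
This is clear for $j=0$. If it holds for $j-1$, then
$$|\beta_{j-1}\gamma_j|\le a+D+n(2D+\varepsilon)+\varepsilon=b-D,$$
so $\beta_j$ is defined. If $j$ is a reset, $(*)$ is property 3. Otherwise $m_j=m_{j-1}+1$, and $(*)$ follows from property 2. This proves the claim. In particular, $\beta_N\in P^b$.

The resets depend on $\gamma$, but they enter only the estimate. The sequence of operations is the same for every $\gamma$, so each $\beta_j$ depends continuously on $\gamma$. Consider the maps
$$F_j:P^c\to P,\qquad F_j(\gamma)=\beta_j\,\gamma_{j+1}\cdots\gamma_N\qquad(0\le j\le N).$$
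By property 1, $F_{j-1}$ is homotopic to $F_j$. The map $F_0$ is the inclusion, and $F_N$ takes values in $P^b$. Since $c$ was arbitrary, this contradicts Lemma 2. ∎

## 4. The second geodesic

We now prove (B). The induction over skeleta follows the outline in [1]. Its recursive filling construction is replaced by a single factorization through a contractible space.

**Theorem 2** (Nabutovsky–Rotman). *If $q\ge1$ and $\pi_q(M)\ne0$, there are two distinct geodesics from $x$ to $y$ of length at most $2qd$.*

*Proof.* Suppose that a minimizing geodesic $\rho$ is the only one. Since $\Lambda$ is closed and $|\rho|<2qd$, we can choose $\varepsilon\in(0,r)$ so that $\Lambda$ misses $(|\rho|,2qD]$, where $D=d+\varepsilon$.

*The space $P^t$ is contractible for $|\rho|<t\le2qD$.* By Lemma 1, it deforms within itself into $P^a$ for any $a\in(|\rho|,t)$. As $a$ decreases to $|\rho|$, the compact sets $P^a$ shrink to $\{\rho\}$. For $\alpha\in P^a$ and $s\in[0,1]$, follow $\alpha$ until time $s|\alpha|$, cross to $\rho(s|\rho|)$ by the minimizing geodesic, and follow the rest of $\rho$. If $a$ is close enough to $|\rho|$, every crossing is shorter than $\min(r,t-a)$. This homotopy then contracts $P^a$ to $\rho$ inside $P^t$.

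Now let $f:S^q\to M$ be continuous. Triangulate $S^q$ so that the image of each closed simplex $\Delta$ has diameter less than $\varepsilon$. On each $\Delta$ choose, as in Step 1, a continuous family of paths $\tau_u$ from $f(u)$ to $y$ with $|\tau_u|\le D$. Put
$$E(\Delta,t)=\{(u,\alpha):\ u\in\Delta,\ \alpha\text{ is a path from }x\text{ to }f(u),\ |\alpha|\le t\}.$$

*For $1\le j\le q$, the inclusion $E(\Delta,(2j-1)D)\to E(\Delta,(2j+1)D)$ is null-homotopic.* Indeed, growing the detour deforms it to the composite
$$(u,\alpha)\longmapsto(u,\alpha\tau_u)\longmapsto(u,\alpha\tau_u\overline{\tau_u}),$$
which factors through the contractible space $\Delta\times P^{2jD}$.

We can therefore build, by induction over skeleta, a continuous map $u\mapsto(h(u),\sigma_u)$ on $S^q$ that sends each $j$-simplex $\Delta$ into $E(\Delta,(2j+1)D)$. At a vertex $u$, take $h(u)=u$ and a minimizing geodesic $\sigma_u$ from $x$ to $f(u)$. For $j\ge1$, the boundary of a $j$-simplex $\Delta$ is already mapped into $E(\Delta,(2j-1)D)$, and the null-homotopy extends the map over $\Delta$.

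The map $h$ sends each simplex into itself, so it is homotopic to the identity. The paths $\sigma_u$ contract $f\circ h$ to $x$. Hence every $f$ is null-homotopic, contradicting $\pi_q(M)\ne0$. ∎
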